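\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\NColl}{NColl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\flux}{flux}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Improbability of Singularities in the Spatial Five-Body Problem}
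\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost every solution of the Newtonian five-body problem in $\R^3$ exists for all time, whatever the masses. The result holds in every dimension $d\ge3$, for pair potentials $Z_{ab}|q_a-q_b|^{-\alpha}$ with $0<\alpha\le1$ and coefficients of any sign. For attractive potentials it extends to a diverging five-body cluster inside a larger system. The main tool is a bound on the speeds of the bodies in terms of the second smallest mutual distance. For arbitrary $n$, this bound shows that singularities have measure zero when $\alpha$ is small or $d\ge 2n-4$. Finally, for all $n$, $d$ and $0<\alpha<2$, Hofer's energy--capacity inequality implies that the set of non-collision singularities has empty interior.
\end{abstract}

\section{Introduction}

Newton's equations determine the motion of $n$ point masses only up to an escape time, and this time can be finite. The first problem on Simon's list \cite{Si} asks whether the initial conditions with finite escape time are \emph{improbable}, that is, of Lebesgue measure zero. This paper answers the question for five bodies in space and gives partial results for every $n$.

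For masses $m_a>0$ at positions $q_a\in\R^d$, $d\ge2$, the equations we consider are
\begin{equation}\label{eq:motion}
m_a\ddot q_a=-\partial_{q_a}V(q),\qquad V(q)=\sum_{a<b}\frac{Z_{ab}}{|q_a-q_b|^{\alpha}},\qquad Z_{ab}\in\R,\quad 0<\alpha<2 .
\end{equation}
Both gravitation and the Coulomb interaction have $\alpha=1$.

By von Zeipel's theorem \cite{vZ}, a singular orbit either converges to a collision configuration or becomes unbounded in finite time. Painlev\'e \cite{Pa} excluded the second behaviour, a \emph{non-collision singularity}, for $n\le3$. Xia \cite{Xi} found it in the spatial five-body problem, and Gerver \cite{Ge} and Xue \cite{Xu} found planar examples, the latter with four bodies.

Collisions are known to be exceptional. Saari proved that Newtonian collisions are improbable \cite{Sa1} and of first category \cite{Sa2}. Fleischer and Knauf \cite{FK2} proved improbability for a class of potentials containing \eqref{eq:motion}, using their Poincar\'e surface method \cite{FK1}. Duignan and Quaschner \cite{DQ} developed the theory of colliding clusters under bounded forces and derived from it a shorter proof in the attractive case.

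Non-collision singularities were shown to be improbable for $n=4$ by Saari \cite{Sa3}; see \cite{Fl,Kn} for general $\alpha$. The strongest result we know for larger $n$ is due to Quaschner \cite{Qu}. It allows arbitrary colliding clusters and several diverging ones, provided that each diverging cluster has exactly four bodies and that their asymptotic directions differ. As recorded there, $n=4$ has remained the only solved case in which non-collision singularities occur. In particular, orbits like Xia's, in which five bodies take part, have not been covered.

We prove the following.
\begin{enumerate}[(1)]
\item For $n=5$, $d\ge3$ and $\alpha\le1$, the set of \emph{all} singular initial conditions is improbable (Theorem~\ref{thm:five}).
\item For the same $d$ and $\alpha$, attractive potentials and any $n$, singularities with one diverging cluster of five bodies and any number of simultaneous collisions are improbable (Theorem~\ref{thm:sub}).
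\item For every $n\ge5$, all singularities are improbable if $\alpha\le\frac{4d-2}{2d(n-4)+5}$, or if $d\ge2n-4$ (Theorem~\ref{thm:alln}).
\item For all $n$, $d$ and $\alpha$, no nonempty open set consists of non-collision singularities (Theorem~\ref{thm:interior}).
\end{enumerate}
Simon's question for $n\ge6$ in $\R^3$, and its planar version for $n\ge5$, are not settled here.

The proofs of (1)--(3) rest on the second smallest mutual distance $\sigma$. As long as $\sigma\ge\ell$, all velocities except the relative velocity of the closest pair are $O(\ell^{-\alpha/2})$, however complicated the motion has been (Proposition~\ref{prop:speed}). The first passage through $\sigma=\ell$ therefore lies on a Poincar\'e surface whose flux can be estimated without classifying the possible orbits. For five Newtonian bodies in $\R^3$ this estimate narrowly fails, and we close the gap by following the orbit back to one earlier encounter (Proposition~\ref{prop:dichotomy}).

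We take the use of surfaces of small flux from \cite{FK1,FK2}, and the treatment of a cluster as a system with bounded forces from \cite{DQ,Qu}. Angular momentum already plays a central role in the four-body results cited above.

\section{Set-up and Notation}

\subsection{Singularities and final clusters}

Let $T^+\in(0,\infty]$ be the escape time of an initial condition for \eqref{eq:motion}, and put $\Sing=\{T^+<\infty\}$. Let $\Coll\subseteq\Sing$ be the subset on which $q(t)$ converges as $t\uparrow T^+$, and $\NColl\subseteq\Sing$ the subset on which $|q(t)|\to\infty$.

A \emph{cluster} is a nonempty set $C$ of bodies. Measured from their barycentre, its positions form a point $q$ of
\[
X=\Bigl\{q\in(\R^d)^C\Bigm|\sum_{a\in C} m_aq_a=0\Bigr\},\qquad \norm{q}^2=\sum_{a\in C}m_a|q_a|^2 .
\]
Its internal moment of inertia, kinetic energy, energy and angular momentum are
\[
J=\tfrac12\norm q^2,\qquad K=\tfrac12\norm{\dot q}^2,\qquad h=K+V_C,\qquad L=\sum_{a\in C}m_a\,q_a\wedge\dot q_a ,
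\]
where $V_C$ contains the terms of $V$ with $a,b\in C$. The \emph{final clusters} of a singular orbit are the classes of the equivalence relation generated by $\liminf_{t\uparrow T^+}|q_a-q_b|=0$, see \cite[Defn.~2.3]{DQ}. We use the following known results.

\begin{theorem}\label{thm:known}
For the system \eqref{eq:motion}:
\begin{enumerate}[(i)]
\item $\Sing=\Coll\cup\NColl$ \textup{\cite[Lem.~3.2, Thm.~3.6]{DQ}}.
\item $\Coll$ has measure zero \textup{\cite{FK2}}.
\item Let all $Z_{ab}<0$. For a final cluster with at least two bodies, either $J\to\infty$ or $J\to0$ as $t\uparrow T^+$. In the second case $h$ and $J^{\alpha/2}K$ are bounded on $[0,T^+)$ \textup{\cite[Cor.~3.8, Thm.~3.24, Cor.~4.7]{DQ}}.
\end{enumerate}
\end{theorem}

\subsection{Admissible motions and Jacobi coordinates}

Fix a cluster $C$ of $k\ge4$ bodies and a number $A\ge1$.

\begin{definition}
An \textbf{admissible motion} is a collision-free solution $q:[0,T^+)\to X$ of
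\[
m_a\ddot q_a=-\partial_{q_a}V_C(q)+F_a(t),\qquad a\in C,
\]
with continuous $F_a$, such that $T^+\le A$, the bounds $|F_a|,|h|,|L|\le A$ hold at all times, and $A^{-1}\le|q_a(0)-q_b(0)|\le A$ for $a\neq b$. A motion or a cluster is \textbf{diverging} if $J\to\infty$ as $t\uparrow T^+$.
\end{definition}

We write $f\lesssim g$ or $f=O(g)$ for inequalities whose constant depends only on $A$, $d$, $\alpha$, the masses and the $Z_{ab}$. The named constants $R_0,c_1,c_2,\dots$ have the same dependence. In particular, no constant depends on the motion or on the parameters $\ell$ and $\eps$ below.

List the $\binom k2$ mutual distances in increasing order, with multiplicity, and call the first two $\delta\le\sigma$. Since $|h|\le A$,
\begin{equation}\label{eq:energy}
\norm{\dot q}\lesssim 1+\delta^{-\alpha/2}.
\end{equation}
To a length $\ell>0$ we always associate the speed
\[
v:=\ell^{-\alpha/2}.
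\]

To define \emph{Jacobi coordinates}, start from single bodies and merge two groups at a time. For $j=1,\dots,k-1$, let $x_j$ be the difference of the barycentres of the groups merged in step $j$, let $\mu_j$ be their reduced mass, and put $y_j=\dot x_j$. There are finitely many such coordinate systems. In each of them
\[
2J=\sum_j\mu_j|x_j|^2,\qquad 2K=\sum_j\mu_j|y_j|^2,\qquad L=\sum_j\mu_j\,x_j\wedge y_j .
\]
The force between two bodies that share a group before step $j$ does not contribute to $\ddot x_j$. If $|x_1|=\delta\le1$, then \eqref{eq:energy} gives
\begin{equation}\label{eq:action}
|x_1||y_1|\lesssim\delta^{1-\alpha/2}\le1 .
\end{equation}

\section{Bounds on the motion of a diverging cluster}

\subsection{Preliminary Lemmas}

The first lemma says that a cluster which has become large expands quickly and contains a close pair.

\begin{lemma}\label{lem:virial}
For an admissible motion put $\rho(t)=\max_{[0,t]}\norm q$. There is $R_0\ge2$, with $R_0\geq 2\norm{q(0)}$ for all admissible motions, such that at every time with $\rho\ge R_0$:
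\begin{enumerate}[(i)]
\item $\dot J\ge\rho^2/(4A)$ and $\norm{\dot q}\ge\rho/(4A)$;
\item $\delta\le1/8$;
\item $\norm q\lesssim\max_{j\ge2}|y_j|$ in any Jacobi coordinates with $|x_1|=\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix such a time $t$ and write $\rho=\rho(t)$. On $[0,t]$ the Lagrange--Jacobi identity gives
\[
\ddot J=(2-\alpha)K+\alpha h+\sum_a q_a\cdot F_a\ge-O(\rho).
\]
Within this interval $J$ rises from at most $\rho^2/8$ to $\rho^2/2$, so $\dot J\ge3\rho^2/(8A)$ at some point of it. Hence $\dot J(t)\ge3\rho^2/(8A)-O(\rho)$. Together with $\dot J\le\rho\norm{\dot q}$, this proves (i) for large $R_0$. After enlarging $R_0$, (ii) follows from (i) and \eqref{eq:energy}. By \eqref{eq:action} we have $\rho^2\lesssim\dot J\lesssim1+\rho\max_{j\ge2}|y_j|$, which gives (iii) for large $R_0$.
\end{proof}

The next lemma bounds the change of velocity under forces that are cut off at distance $\ell$. Its constant does not depend on the initial velocities or on the length of the time interval. The proof groups the bodies by velocity, a device familiar from the study of final evolutions \cite{MS}.

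\begin{lemma}[Bounded deflection]\label{lem:deflection}
Let $z_1,\dots,z_N:[s,t]\to\R^d$ satisfy $M_a\ddot z_a=\sum_{b\ne a}G_{ab}+f_a$, where $M_a>0$, the forces are continuous in time, and
\[
G_{ab}=-G_{ba},\qquad |G_{ab}|\le\Gamma\,(\ell+|z_a-z_b|)^{-1-\alpha},\qquad\int_s^t|f_a|\le\Gamma v .
\]
Then $|\dot z_a(t)-\dot z_a(s)|\le c\,v$, where $c$ depends only on $\Gamma$, $\alpha$ and $M_1,\dots,M_N$.
\end{lemma}

\begin{proof}
Measuring length in units of $\ell$ and time in units of $\ell/v$, we may assume $\ell=v=1$. We use induction on $N$, the case $N=1$ being clear. Let $c'$ be a constant valid for every proper subfamily with $\Gamma+1$ in place of $\Gamma$, and put $g=\max\{8c',4N\Gamma/\alpha\}$.

Let $s'$ be the first time at which two velocities differ by at least $Ng$, with $s'=t$ if there is none. If $s'>s$, then on $[s,s']$ every velocity is within $Ng$ of that of the barycentre, and the total momentum changes by at most $N\Gamma$. In all cases, therefore,
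\[
|\dot z_a(s')-\dot z_a(s)|\le2Ng+N\Gamma\big/\textstyle\sum_bM_b .
\]

Suppose $s'<t$. Project the velocities at time $s'$ onto the unit vector $e$ along their largest difference. Two consecutive projections differ by at least $g$. So the indices split into nonempty sets $P$ and $Q$ such that $e\cdot(\dot z_a-\dot z_b)\ge g$ at time $s'$ for all $a\in P$, $b\in Q$. Let $[s',t']\subseteq[s',t]$ be the maximal interval on which all these differences are at least $g/2$. Substituting $r=e\cdot(z_a-z_b)$ gives
\[
\int_{s'}^{t'}|G_{ab}|\le\frac{2\Gamma}{g}\int_\R\frac{dr}{(1+|r|)^{1+\alpha}}=\frac{4\Gamma}{\alpha g}\le\frac1N\qquad(a\in P,\ b\in Q).
\]
If we absorb these forces into the $f_a$, then $P$ and $Q$ separately satisfy the hypotheses with $\Gamma+1$ on every subinterval of $[s',t']$. There each velocity stays within $c'$ of its value at $s'$, so the differences stay at least $g-2c'\ge3g/4$. Hence $t'=t$, and the lemma follows.
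\end{proof}

\subsection{Speeds and the second smallest distance}

\begin{proposition}\label{prop:speed}
Let $0<\ell\le1/A$, and suppose that an admissible motion has $\sigma\ge\ell$ on $[0,t]$.
\begin{enumerate}[(i)]
\item If $B$ is a closest pair at time $t$, then the barycentre of $B$ and all bodies outside $B$ have speed $O(v)$ at time $t$.
\item $\norm{q(t)-q(s)}\lesssim\ell+v\,(t-s)$ for $0\le s\le t$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $\delta(t)\ge\ell/2$, use \eqref{eq:energy}. Otherwise let $s<t$ be the last time at which the bodies of $B$ are at distance $\ell/2$. It exists because their initial distance is at least $\ell$. On $[s,t]$ all other distances are at least $\ell$, since $\sigma\ge\ell$. In particular $\delta(s)=\ell/2$, and all speeds at time $s$ are $O(v)$.

Replace $B$ by one body at its barycentre $q_B$. For $a\in B$ and $b\notin B$ we have $\ell+|q_B-q_b|\le\frac52|q_a-q_b|$ on $[s,t]$. Hence the resulting $k-1$ bodies satisfy the hypotheses of Lemma~\ref{lem:deflection} with $\Gamma=O(1)$, and (i) follows.

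(ii) Let $\Pi_{ab}$ be the linear map that replaces $q_a$ and $q_b$ by their barycentre. Choose a smooth function $\chi$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$, and set
\[
\tilde q=q-\sum_{a<b}\chi\bigl(|q_a-q_b|/\ell\bigr)\,(q-\Pi_{ab}q).
\]
Then $\norm{\tilde q-q}\lesssim\ell$, and $q\mapsto\tilde q$ has Lipschitz constant $O(1)$. When $\delta\ge\ell/4$, the speed of $\tilde q$ is $O(v)$ by \eqref{eq:energy}. When $\delta<\ell/4$, we have $\tilde q=\Pi_{ab}q$ for the closest pair, and the speed is $O(v)$ by (i). Integration gives (ii).
\end{proof}

By (ii), a diverging admissible motion cannot have $\sigma>\ell$ at all times. For $\ell<1/A$ we may thus define
\[
t_\ell:=\min\{t\in[0,T^+)\mid\sigma(t)=\ell\}.
\]
At time $t_\ell$ choose two distinct pairs realising $\delta$ and $\sigma$. We call Jacobi coordinates \emph{adapted} if step 1 merges the first pair and step 2 merges the groups containing the bodies of the second pair. These two steps produce $k-2$ groups, each of diameter at most $2\ell$ at time $t_\ell$.

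\begin{corollary}\label{cor:first}
There is a constant $c_1$ with the following property. Given $\eps>0$ and a diverging admissible motion, for all sufficiently small $\ell$ the state at time $t_\ell$ satisfies, in any adapted Jacobi coordinates,
\begin{equation}\label{eq:S}
\begin{gathered}
|q_a-q_b|=\ell,\qquad |x_1|=\delta\le\ell,\qquad |h|\le A,\qquad |y_j|\le c_1v\quad(j\ge2),\\
|x_j|\le\eps v\quad(j\ge3),\qquad\Bigl|\sum_{j\ge3}\mu_j\,x_j\wedge y_j\Bigr|\le c_1 .
\end{gathered}
\end{equation}
Here $a$ and $b$ are suitable bodies, one from each of the groups merged in step 2. Moreover,
\begin{equation}\label{eq:rank}
\Bigl|L-\sum_{j\ge3}\mu_j\,x_j\wedge y_j\Bigr|\lesssim\ell^{1-\alpha/2}\qquad\text{at time }t_\ell .
\end{equation}
\end{corollary}

\begin{proof}
The bound on the $y_j$ is Proposition~\ref{prop:speed}(i). With $|x_2|\le2\ell$ and \eqref{eq:action} it yields \eqref{eq:rank}, and hence the last condition in \eqref{eq:S}. For fixed $s<T^+$ we have $t_\ell>s$ once $\ell$ is small. So Proposition~\ref{prop:speed}(ii) gives
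\[
\limsup_{\ell\to0}\norm{q(t_\ell)}/v\lesssim T^+-s .
\]
Letting $s\uparrow T^+$ shows that $\norm{q(t_\ell)}/v\to0$, which gives the bound on the $x_j$. The other conditions hold by definition.
\end{proof}

\subsection{The preceding encounter for five bodies}

For five bodies there are three groups at time $t_\ell$: a triple and two single bodies, or two pairs and a single body. Going back in time, we reach a moment at which two of the groups were in contact. If their barycentres were close then, their relative angular momentum is restricted at time $t_\ell$. If not, one group was widely spread. Its two parts must then have come together at high speed and with accurate aim. The next proposition makes this alternative precise.

\begin{proposition}\label{prop:dichotomy}
Let $k=5$ and $\alpha\le1$. There are constants $c_2,\eps_0>0$ and a finite set $\Theta\subset\R\setminus\{0\}$ such that the following holds for $0<\eps\le\eps_0$. For every diverging admissible motion and all sufficiently small $\ell$, one of two cases occurs.
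\begin{enumerate}[(I)]
\item At time $t_\ell$, in some Jacobi coordinates, \eqref{eq:S} holds and $|x_3\wedge y_3|\le v/\eps$.
\item At some time $\tau<t_\ell$, in some Jacobi coordinates and for some $\theta\in\Theta$, the state satisfies the following conditions, where $u=|y_2|$ and $w=\max_{j\ge2}|y_j|$:
\begin{gather}
|x_2|=1,\qquad|x_1|=\delta\le1,\qquad|h|\le A,\qquad\norm q\le c_2w,\label{eq:IIa}\\
1\le u\le w\le c_2v,\qquad uw\ge v/(c_2\eps),\label{eq:IIb}\\
|x_3\wedge(y_3+\theta y_2)|\le c_2w,\label{eq:IIc}\\
|x_2\wedge y_2|\le u^{-3/4},\label{eq:IId}\\
|\mu_3\,x_3\wedge y_3+\mu_4\,x_4\wedge y_4|\le c_2 .\label{eq:IIe}
\end{gather}
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\ell<\frac12$ so small that Corollary~\ref{cor:first} applies. We decrease $\eps_0$ finitely many times, independently of the motion and of $\ell$.

\emph{Step 1: the last contact.} Let $\cC$ be the decomposition into three groups at time $t_\ell$. Let $s$ be the last time in $[0,t_\ell]$ at which two bodies from different groups of $\cC$ are at distance at most $A$, and call these bodies $a$ and $b$. Such a time exists because of the initial condition. Choose adapted coordinates in which $x_3$ is the barycentre of the group of $a$ minus that of the group of $b$.

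On $(s,t_\ell]$ all distances between different groups exceed $A\ge1$, so $|\ddot x_3|\lesssim1$ there. With $D:=|x_3(s)|$, Taylor's formula gives $|x_3(t_\ell)-(t_\ell-s)y_3(t_\ell)|\le D+O(1)$. Hence
\[
|x_3\wedge y_3|(t_\ell)\le(D+O(1))\,|y_3(t_\ell)| .
\]
Assume that (I) fails, so that the left side exceeds $v/\eps$. Since $|y_3(t_\ell)|\le c_1v$, for small $\eps_0$ we obtain
\begin{equation}\label{eq:D}
D\gtrsim1/\eps,\qquad D\,|y_3(t_\ell)|\ge v/(2\eps).
\end{equation}
In particular $s<t_\ell$, because $s=t_\ell$ would give $D\le A+4\ell$. Also $\norm{q(s)}\ge R_0$, so Lemma~\ref{lem:virial} applies at all times from $s$ on.

\emph{Step 2: the approach.} Let $B$ be a closest pair at time $s$. As $\delta\le1/8$, it lies in one group of $\cC$. Change the first two Jacobi steps so that step 1 merges $B$ and step 2 again produces $\cC$. This leaves $x_3$ and $x_4$ unchanged. On $[s,t_\ell]$,
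\begin{equation}\label{eq:others}
\text{every pair other than $B$ has distance at least }\min\{1,|x_2|-|x_1|\}.
\end{equation}
We can write $q_a-q_b=x_3+\theta x_2+\theta'x_1$, where $\theta,\theta'\in[-1,1]$ belong to a finite set determined by the masses. At time $s$ this gives $D\le A+1+|\theta||x_2(s)|$. Thus $\theta\ne0$ and $|x_2(s)|\ge D/2>1$. Since $|x_2(t_\ell)|\le2\ell<1$, there is a first time $\tau\in(s,t_\ell)$ with $|x_2|=1$.

On $[s,\tau]$, the inequality $|x_1|\le1/4$ implies $|x_1|=\delta\le1/8$ by \eqref{eq:others}. By continuity, $|x_1|=\delta\le1/8$ on all of $[s,\tau]$. All other distances are then at least $7/8$, so $|\ddot x_j|\lesssim1$ on $[s,\tau]$ for $j\ge2$.

Let $u$ and $w$ be evaluated at $\tau$. Lemma~\ref{lem:virial}(iii) completes \eqref{eq:IIa}, and Proposition~\ref{prop:speed}(i) gives $w\lesssim v$. The vector $x_2$ moves a distance of at least $D/2-1$ in time at most $A$ with bounded acceleration. Therefore
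\[
u\gtrsim D\gtrsim1/\eps ,
\]
and we can make $u$ as large as we wish by decreasing $\eps_0$. Also $|y_3(t_\ell)|\le w+O(1)\lesssim w$, so \eqref{eq:D} gives \eqref{eq:IIb}.

The vector $z=x_3+\theta x_2$ satisfies $|z(s)|\le A+1$ and has bounded acceleration on $[s,\tau]$. As $|x_2(\tau)|=1$, it follows that $|x_3(\tau)-(\tau-s)\dot z(\tau)|\lesssim1$. Taking the wedge product with $\dot z(\tau)$ proves \eqref{eq:IIc}.

\emph{Step 3: the aim.} Suppose that $|x_2\wedge y_2|(\tau)>u^{-3/4}$, and put $\beta=\frac14u^{-7/4}$. Because $\alpha\le1$ and $\delta\le1$, \eqref{eq:energy} gives
\begin{equation}\label{eq:tight}
\delta\lesssim u^{-2}\qquad\text{at all times in $[\tau,t_\ell]$ at which }|y_2|\ge u/2 .
\end{equation}
So for large $u$ the conditions
\begin{equation}\label{eq:boot}
|x_1|\le\beta/2,\qquad|y_2-y_2(\tau)|\le u/2,\qquad|x_2|\ge\beta
\end{equation}
hold at $\tau$. Let $[\tau,\tau']\subseteq[\tau,t_\ell]$ be the maximal interval on which they hold. We show that all three are strict there.

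By \eqref{eq:others}, every pair other than $B$ has distance at least $\min\{1,|x_2|/2\}\ge\beta/2$ on this interval. Hence $|x_1|=\delta$, and \eqref{eq:tight} makes the first condition strict. Moreover $|\ddot x_2|\lesssim1+|x_2|^{-2}$. The function $r=x_2\cdot y_2(\tau)/u$ satisfies $\dot r\ge u/2$ and $|x_2|\ge\max\{\beta,|r|\}$. Thus
\[
\int_\tau^{\tau'}|\ddot x_2|\,dt\lesssim1+\frac1u\int_\R\frac{dr}{\max\{\beta,|r|\}^2}\lesssim u^{3/4},
\]
which makes the second condition strict.

The third is strict whenever $r>1$. Since $r(\tau)\ge-1$, the times with $r\le1$ form an initial interval of length at most $4/u$, on which $|x_2|\le7$. There $|x_2\wedge\ddot x_2|\lesssim1/|x_2|$, so the change of $x_2\wedge y_2$ is
\[
\lesssim\frac1u\int_{-1}^1\frac{dr}{\max\{\beta,|r|\}}\lesssim\frac{\log u}{u}.
\]
For large $u$ we therefore keep $|x_2\wedge y_2|\ge\frac12u^{-3/4}$. With $|y_2|\le\frac32u$ this gives $|x_2|\ge\frac13u^{-7/4}>\beta$.

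It follows that $\tau'=t_\ell$, and so $\ell=\sigma(t_\ell)\ge\beta/2=\frac18u^{-7/4}$. On the other hand, $\ell=v^{-2/\alpha}\le v^{-2}\lesssim u^{-2}$. For large $u$ this is a contradiction, which proves \eqref{eq:IId}. Finally, \eqref{eq:IIe} follows from $|L|\le A$, \eqref{eq:action} and \eqref{eq:IId}.
\end{proof}

\section{Poincar\'e surfaces and their flux}

Let $\Sigma(\ell,\eps)\subset X\times X$ be the set of states that satisfy \eqref{eq:S} in some Jacobi coordinates. For $k=5$, let $\Sigma_{\mathrm I}(\ell,\eps)$ and $\Sigma_{\mathrm{II}}(\ell,\eps)$ be the sets of states that satisfy the conditions in cases (I) and (II) of Proposition~\ref{prop:dichotomy}.

Each of these sets is a finite union of Borel pieces, one for each choice of the coordinates and of $a,b$ or $\theta$. A piece $S$ lies in a hypersurface $\{|\xi(q)|=\text{const}\}$, where $\xi$ is the linear map $q_a-q_b$ or $x_2$. We put
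\[
\flux(S):=\int_S|\xi(\dot q)|\,dS ,
\]
and define the flux of a union as the sum over its pieces. Up to bounded factors, the surface measure $dS$ is the product of the spherical measure in $\xi$ and Lebesgue measure in complementary linear coordinates.

\subsection{Energy and angular momentum constraints}

\begin{lemma}\label{lem:shell}
Fix $q$ with $|x_1|=\delta\le1$, and fix $y_2,\dots,y_{k-1}$. Then the set of $y_1$ with $|h|\le A$ has volume $O(|x_1|^{-\alpha(d-2)/2})$.
\end{lemma}

\begin{proof}
The variable $r=|y_1|^2$ is confined to an interval of length $4A/\mu_1$, and $r\lesssim\delta^{-\alpha}$. The radial volume element is a multiple of $r^{(d-2)/2}\,dr$.
\end{proof}

\begin{lemma}\label{lem:angular}
Let $R,W,\lambda,c,\mu,\mu'>0$ and let $\Lambda$ be any bivector. Let $x,x'$ range over the ball of radius $R$ in $\R^d$, and $y,y'$ over the ball of radius $W$. Then, with constants depending only on $d,c,\mu,\mu'$:
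\begin{enumerate}[(i)]
\item $\vol\{(x,y):|x\wedge y-\Lambda|\le c\}\lesssim RW\,(1+|\Lambda|)^{2-d}$;
\item $\vol\{(x,y,x',y'):|x\wedge y|\le\lambda,\ |\mu\,x\wedge y+\mu'x'\wedge y'-\Lambda|\le c\}\lesssim(RW)^2\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\neq0$ let $y^\perp$ be the component of $y$ orthogonal to $x$. The map $y^\perp\mapsto x\wedge y$ is a similarity of ratio $|x|$ onto a $(d-1)$-dimensional space.

(i) For fixed $x$, the allowed $y$ therefore have volume $O(W|x|^{1-d})$. In polar coordinates for $x$, the total volume is $O(RW)$ times the measure of the possible directions $x/|x|$. This suffices if $|\Lambda|\le2c$. Otherwise fix one solution $(x_0,y_0)$, so that $|x_0\wedge y_0|\ge|\Lambda|/2$. Every solution satisfies
\[
|x\wedge x_0\wedge y_0|=|x\wedge(x_0\wedge y_0-x\wedge y)|\le2c|x| .
\]
So $x/|x|$ lies within $4c/|\Lambda|$ of the plane spanned by $x_0$ and $y_0$. These directions have measure $O(|\Lambda|^{2-d})$.

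(ii) By (i), integration over $(x',y')$ gives $O(RW|\mu\,x\wedge y-\Lambda|^{2-d})$. The integral of $|\eta|^{2-d}$ over any ball of radius $\lambda$ in $\R^{d-1}$ is $O(\lambda)$. Project $\Lambda$ orthogonally onto the space $x\wedge\R^d$, which can only increase the integrand. Integration over $y$ then gives $O(RW\cdot W|x|^{1-d}\lambda)$, and integration over $x$ finishes the proof.
\end{proof}

\subsection{The flux estimates}

\begin{proposition}\label{prop:flux}
Let $0<\ell,\eps<1$.
\begin{enumerate}[(i)]
\item If $k\ge5$ and $\alpha\le\dfrac{4d-2}{2d(k-4)+5}$, then $\flux\Sigma(\ell,\eps)\lesssim\eps$.
\item If $k=5$, $d=3$ and $\alpha\le1$, then $\flux\Sigma_{\mathrm I}(\ell,\eps)\lesssim\eps$ and $\flux\Sigma_{\mathrm{II}}(\ell,\eps)\lesssim\eps^{1/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
On a piece of $\Sigma$ we use the position coordinates $(x_1,\xi,x_3,\dots,x_{k-1})$, where $\xi=q_a-q_b$. The integrand is $O(|x_1|^{-\alpha/2})$ by \eqref{eq:energy}. Fix $(x_j,y_j)$ for $j\ge3$. Integrate first over $y_1$, using Lemma~\ref{lem:shell}, and then over $y_2$, $\xi$ and $x_1$. The result is
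\begin{equation}\label{eq:inner}
\lesssim v^d\,\ell^{d-1}\int_{|x_1|\le\ell}|x_1|^{-\alpha(d-1)/2}\,dx_1\lesssim(\ell v)^{2d-1}=v^{-(2d-1)(2/\alpha-1)} .
\end{equation}

(i) Apply Lemma~\ref{lem:angular}(ii) to $(x_3,y_3,x_4,y_4)$ with $R=\eps v$, $W=c_1v$ and $\lambda=RW$. Each further pair $(x_j,y_j)$ contributes $O((RW)^d)$. With $\kappa=3+d(k-5)$ we get
\[
\flux\Sigma(\ell,\eps)\lesssim\eps^\kappa\,v^{2\kappa-(2d-1)(2/\alpha-1)} .
\]
The hypothesis on $\alpha$ says exactly that the exponent of $v$ is not positive.

(ii) Now \eqref{eq:inner} is $O(v^{-5})$. Lemma~\ref{lem:angular}(ii) with $\lambda=v/\eps$ gives
\[
\flux\Sigma_{\mathrm I}(\ell,\eps)\lesssim v^{-5}\,(\eps v^2)^2\,\frac v\eps=\eps .
\]

Split a piece of $\Sigma_{\mathrm{II}}$ into the parts with $W\le w<2W$, where $W$ runs over the powers of $2$ in $[1,c_2v]$. The integrand is $u$. On one such part all $|x_j|$ are $O(W)$, and we integrate in the following order.

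\emph{The variables $y_1,x_1$.} By \eqref{eq:energy} and $\alpha\le1$ we have $|x_1|\lesssim W^{-2}$. By Lemma~\ref{lem:shell}, these variables contribute
\[
\lesssim\int_{|x_1|\lesssim W^{-2}}|x_1|^{-1/2}\,dx_1\lesssim W^{-5}.
\]

\emph{The variables $x_4,y_4$.} By \eqref{eq:IIe} and Lemma~\ref{lem:angular}(i), they contribute $O(W^2/|x_3\wedge y_3|)$.

\emph{The variables $y_3,x_3$.} Let $\perp$ denote the component orthogonal to $x_3$. The component of $y_3$ along $x_3$ lies in an interval of length $4W$. By \eqref{eq:IIc}, $y_3^\perp$ lies in the disc of radius $c_2W/|x_3|$ about $-\theta y_2^\perp$. In the plane,
\[
\int_{|\eta-\eta_0|\le r}\frac{d\eta}{|\eta|}\lesssim\min\Bigl\{r,\frac{r^2}{|\eta_0|}\Bigr\}\le r^{7/4}|\eta_0|^{-3/4}.
\]
As $\theta$ belongs to a finite set of nonzero numbers, it follows that
\[
\int\frac{W^2}{|x_3\wedge y_3|}\,dy_3\lesssim W^{19/4}\,|x_3|^{-11/4}\,|y_2^\perp|^{-3/4}.
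\]
Here $|y_2^\perp|=u\sin\varphi$, where $\varphi$ is the angle between $x_3$ and $y_2$, and $(\sin\varphi)^{-3/4}$ is integrable on the sphere. Integration over $|x_3|\lesssim W$ thus gives $O(W^5u^{-3/4})$.

\emph{The variables $y_2,x_2$.} The powers of $W$ have cancelled, and it remains to integrate $u^{1/4}$. The vector $x_2$ lies on the unit sphere. By \eqref{eq:IId}, the $y_2$ with $U\le u<2U$ have volume $O(U\cdot U^{-3/2})$, so they contribute $O(U^{-1/4})$. By \eqref{eq:IIb} we have $u\ge v/(2c_2\eps W)$. The sum over dyadic $U$ is therefore $O((\eps W/v)^{1/4})$.

Summing over the dyadic values $W\le c_2v$ gives $O(\eps^{1/4})$.
\end{proof}

\section{Application to improbability of singularities}

We return to the full system \eqref{eq:motion}. Given a cluster $C$, write a phase space point as $(q,\dot q,\zeta)$. Here $(q,\dot q)\in X\times X$ is the internal state of $C$, and $\zeta$ collects the positions and velocities of the barycentre of $C$ and of all bodies outside $C$. These are linear coordinates, so the flow preserves their Lebesgue measure.

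\begin{proposition}\label{prop:null}
Let $C$ have $k$ bodies, where $(k,d,\alpha)$ satisfies the hypothesis of part (i) or part (ii) of Proposition~\ref{prop:flux}. Let $A\ge1$ and let $\cW$ be a Borel set of finite volume in $\zeta$-space. Let $\mathcal N\subseteq\Sing$ be the set on which the internal motion of $C$ is admissible and diverging and $\zeta(t)\in\cW$ for all $t\in[0,T^+)$. Then $\mathcal N$ has measure zero.
\end{proposition}

\begin{proof}
Let $\Phi_t$ be the flow and $S$ one of the pieces above. Consider the smooth map $(t,z)\mapsto\Phi_{-t}(z)$, where it is defined, for $z$ in the hypersurface containing $S\times\cW$. By Liouville's theorem, its Jacobian is the normal component of the vector field at $z$, which is $O(|\xi(\dot q)|)$. By the area formula, the initial conditions whose orbits meet $S\times\cW$ at some time in $[0,A]$ have outer measure
\[
\lesssim\flux(S)\,\vol(\cW).
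\]
This upper bound needs neither injectivity nor transversality.

Fix a small $\eps>0$. Let $S_\ell$ be $\Sigma(\ell,\eps)$ under hypothesis (i), and $\Sigma_{\mathrm I}(\ell,\eps)\cup\Sigma_{\mathrm{II}}(\ell,\eps)$ under hypothesis (ii). Let $E_j$ be the set of initial conditions whose orbits meet $S_{1/j}\times\cW$ during $[0,A]$. By Proposition~\ref{prop:flux}, $E_j$ has outer measure $O(\eps^{1/4}\vol\cW)$, uniformly in $j\geq2$. By Corollary~\ref{cor:first} or Proposition~\ref{prop:dichotomy},
\[
\mathcal N\subseteq\bigcup_{i\ge2}\bigcap_{j\ge i}E_j .
\]
The union is increasing, so $\mathcal N$ obeys the same bound. Now let $\eps\to0$.
\end{proof}

\begin{theorem}[Five bodies]\label{thm:five}
Let $n=5$, $d\ge3$ and $0<\alpha\le1$. For all masses and all real $Z_{ab}$, the set $\Sing$ has Lebesgue measure zero. In particular, almost every solution of the Newtonian five-body problem in $\R^3$ is defined for all $t\in\R$.
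\end{theorem}

\begin{proof}
By Theorem~\ref{thm:known} it suffices to treat $\NColl$. Let $C$ consist of all bodies. Then $F_a=0$, the quantities $h$ and $L$ are constant, and the barycentre moves uniformly. So $\NColl$ is the union over $A\in\N$ of the sets $\mathcal N$ of Proposition~\ref{prop:null} with $\cW=\{|\zeta|\le A\}$. For $d=3$, hypothesis (ii) of Proposition~\ref{prop:flux} holds. For $d\ge4$, hypothesis (i) holds because $4d-2>2d+5$. Time reversal gives the statement for negative times.
\end{proof}

\begin{theorem}[Five-body subsystems]\label{thm:sub}
Let $n\ge5$, $d\ge3$, $0<\alpha\le1$ and all $Z_{ab}<0$. The singular initial conditions for which exactly one final cluster diverges, and this cluster has five bodies, form a set of measure zero.
\end{theorem}

\begin{proof}
Fix the decomposition into final clusters, with diverging cluster $C$, and consider one such orbit. Distances between different final clusters are bounded below on $[0,T^+)$. Hence the forces and potentials between them are bounded, and so are their barycentres and the velocities of these.

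Let $(q',\dot q')$ be the internal state of another final cluster with at least two bodies. By Theorem~\ref{thm:known}(iii) its internal energy is bounded, and for some $A$
\begin{equation}\label{eq:collset}
\norm{q'}\le A,\qquad\norm{\dot q'}\le A\norm{q'}^{-\alpha/2}\qquad\text{on }[0,T^+).
\end{equation}
In particular its internal angular momentum is bounded. Conservation of the total energy and angular momentum now shows that $h$ and $L$ are bounded for $C$. So the internal motion of $C$ is admissible for large $A\in\N$.

If $q'$ ranges over a space of dimension $N$, then \eqref{eq:collset} defines a set whose volume is a multiple of $\int_0^Ar^{N-1-N\alpha/2}\,dr<\infty$; compare \cite[Prop.~5.3]{DQ}. For large $A$, therefore, $\zeta$ stays in a set of finite volume that depends only on $A$ and the decomposition. Proposition~\ref{prop:null} applies as in the previous proof, and we take a countable union.
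\end{proof}

\begin{theorem}[Any number of bodies]\label{thm:alln}
Let $n\ge5$, $d\ge2$ and $0<\alpha<2$, with arbitrary masses and real $Z_{ab}$. Then $\Sing$ has measure zero if
\[
\alpha\le\frac{4d-2}{2d(n-4)+5}\qquad\text{or}\qquad d\ge2n-4 .
\]
\end{theorem}

\begin{proof}
Under the first condition, repeat the proof of Theorem~\ref{thm:five} with hypothesis (i) and $k=n$.

For the second condition we use the rank of the angular momentum, as is done for three bodies in $\R^4$ in \cite{AD}. Take an orbit in $\NColl$ and let $\ell\to0$ in \eqref{eq:rank}. The constant bivector $L$ is then a limit of sums of $n-3$ decomposable bivectors. Hence $L^{\wedge(n-2)}=0$. This is a polynomial condition on the initial data. It is nontrivial when $d\ge2n-4$: take $x_j=e_{2j-1}$ and $y_j=e_{2j}$ for $j\le n-2$, and $y_{n-1}=0$. So $\NColl$ has measure zero, and Theorem~\ref{thm:known} completes the proof.
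\end{proof}

\section{Non-collision singularities have empty interior}

For general $n$ the surfaces above need not have small flux. However, a diverging orbit always contains a close pair, so the product $\delta\norm{\dot q}$ becomes small. Symplectic rigidity prevents this from happening to a whole open set of orbits. We use the following form of the energy--capacity inequality.

\begin{theorem}[Hofer {\cite{Ho}, \cite[Ch.~5]{HZ}}]\label{thm:hofer}
Let $Y\subset\R^{2N}$ be the image of a closed $2N$-dimensional ball of radius $r$ under a symplectic embedding. If the time-one map of a Hamiltonian $G\in C_c^\infty(\R^{2N})$ sends $Y$ to a set disjoint from $Y$, then $\pi r^2\le\max G-\min G$.
\end{theorem}

Let $C$ consist of all $n$ bodies. Identify $(X,\norm\cdot)$ with Euclidean $\R^N$, where $N=d(n-1)$. The internal motion is then Hamiltonian, with $p=\dot q$ and Hamiltonian $h$.

\begin{lemma}\label{lem:thin}
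Let $c>0$, and let $Y$ be as in Theorem~\ref{thm:hofer}. If $0<\delta\le\delta_0$ and $\norm p\le c\,\delta^{-\alpha/2}$ on $Y$, then $r^2\lesssim c\,\delta_0^{1-\alpha/2}$.
\end{lemma}

\begin{proof}
Put $U=\sum_{a<b}|q_a-q_b|^{-1}$, so that $\delta^{-1}\le U\lesssim\delta^{-1}$. We claim that $\norm{\nabla U}\gtrsim\delta^{-2}$. If not, homogeneity and relabelling give a sequence of configurations with $\delta=|q_1-q_2|=1$ and $\partial_{q_a}U\to0$ for all $a$. Along a subsequence, each $q_a-q_1$ converges or tends to infinity. The convergent ones include $a=1,2$. Their limit is a collision-free critical point of the corresponding partial sum of $U$. This contradicts Euler's identity, since that sum is positive and homogeneous of degree $-1$.

Thus there is a constant $M$ such that $f(q)=Mc\,U^{\alpha/2-1}$ satisfies
\[
\norm{\nabla f}\ge3c\,\delta^{-\alpha/2},\qquad0<f\le Mc\,\delta^{1-\alpha/2}.
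\]
The Hamiltonian flow of $f$ is $(q,p)\mapsto(q,p-t\nabla f(q))$, and at $t=1$ it moves $Y$ off itself. The set swept out by $Y$ for $0\le t\le1$ is a compact subset of $\{0<\delta<2\delta_0\}$. Multiply $f$ by a cutoff with values in $[0,1]$ that has compact support in this open set and equals $1$ near the swept set. Theorem~\ref{thm:hofer} then gives $\pi r^2\le Mc\,(2\delta_0)^{1-\alpha/2}$.
\end{proof}

\begin{theorem}\label{thm:interior}
For all $n\ge4$, $d\ge2$ and $0<\alpha<2$, all masses and all real $Z_{ab}$, the set $\NColl$ has empty interior.
\end{theorem}

\begin{proof}
The barycentre plays no role, so suppose that a nonempty open set $O\subset X\times X$ consists of non-collision singularities. The sets $\{T^+\le A\}$ are closed in phase space, because $T^+$ is lower semicontinuous. By Baire's theorem we may shrink $O$ so that all motions starting in $O$ are admissible with the same $A$. By Lemma~\ref{lem:virial}, each of them crosses every sphere $\norm q=R\ge R_0$ exactly once, transversally and outwards. By the same lemma and \eqref{eq:energy}, the crossing point satisfies
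\begin{equation}\label{eq:cross}
R\lesssim\norm p\lesssim\delta^{-\alpha/2}.
\end{equation}

Fix $E\in h(O)$ and put $P_R=\{\norm q=R,\ h=E,\ q\cdot p>0\}$. Polar coordinates
\[
(\omega,\eta,\rho,p_\rho)\longmapsto(q,p)=(\rho\,\omega,\ p_\rho\,\omega+\eta/\rho)
\]
define a symplectomorphism from $T^*S^{N-1}\times T^*(0,\infty)$ onto $T^*(\R^N\setminus\{0\})$. On $P_R$ we have $\rho=R$, and $p_\rho>0$ is determined by the energy. So $(\omega,\eta)$ identifies $P_R$ symplectically with an open subset of $T^*S^{N-1}$.

The orbits from $O$ meet $P_{R_0}$ in a nonempty open set. By Darboux's theorem, this set contains a symplectically embedded closed ball $B^{2N-2}(r)$ for some $0<r\le1$. Following the flow to $P_R$ defines a smooth map on this ball, by transversality. The map is symplectic, as a Poincar\'e map within an energy level. It is injective because $\norm q$ increases strictly beyond $R_0$. For every $R\ge R_0$ we thus obtain a symplectic embedding of the same ball into $T^*S^{N-1}$.

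Take the product of this embedding with the disc of radius $r$ about $(\rho,p_\rho)=(R,0)$. Since $B^{2N}(r)\subset B^{2N-2}(r)\times B^2(r)$, we get a symplectically embedded ball $Y_R\subset\R^{2N}$ of radius $r$. A point of $Y_R$ differs from a crossing point in three ways: $q$ is multiplied by $\rho/R\in[\frac12,\frac32]$, the tangential momentum is divided by this factor, and the radial momentum is replaced by a number in $[-1,1]$. By \eqref{eq:cross}, therefore,
\[
0<\delta\lesssim R^{-2/\alpha},\qquad\norm p\lesssim\delta^{-\alpha/2}\qquad\text{on }Y_R .
\]
Lemma~\ref{lem:thin} gives $r^2\lesssim R^{1-2/\alpha}$. This is false for large $R$, since $r$ does not depend on $R$.
\end{proof}

\section{Conclusion}

The second smallest mutual distance controls the speeds in an $n$-body system, and its first passage times give Poincar\'e surfaces for all non-collision orbits at once. Together with energy, angular momentum and one earlier encounter, this settles Simon's question for five bodies in space.

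The question remains open for six or more Newtonian bodies in $\R^3$. A heuristic count suggests that a further idea is needed. For $n=6$, the proof of Proposition~\ref{prop:flux}(i) gives a flux bound of order $v^7$. One earlier encounter, even if located to within the distance $\ell$, should gain only a factor $(\ell/v)^2=v^{-6}$. For five Newtonian bodies in the plane the corresponding factors are $v^3$ and $v^{-3}$, so that case appears to be exactly critical. Our planar five-body result covers only $\alpha\le2/3$.

Theorem~\ref{thm:interior} does not show that $\NColl$ is of first category. Its proof needs a whole ball of orbits that reach a large sphere, and collision orbits might meet every such ball. Removing this obstacle would show that global solutions are generic for every $n$.

\end{document}
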